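\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Lane--Emden problems above Lipschitz graphs]{Lane--Emden equations and systems above Lipschitz graphs: Liouville theorems, the sharp dimension, and a priori estimates on all Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lane--Emden problems in the region above an arbitrary Lipschitz graph in $\R^n$. For $-\Delta u=u^p$ we show that the Liouville theorem holds in all such regions and for all $p>1$ if and only if $n\le3$. For $n\ge4$ it holds up to and including the Sobolev exponent, and bounded counterexamples exist for every $p>\frac{n+1}{n-3}$. The latter exponent is the exact threshold among solutions with scale invariant decay. For Lane--Emden systems of fractional, second or higher order we prove the Liouville theorem everywhere below the critical hyperbola, with no growth assumption. This gives a priori estimates and existence of solutions for non-variational equations and systems on every bounded Lipschitz domain. The nonexistence results all come from one pointwise inequality for the Green function, tested with a cut-off function that is constant wherever the solution concentrates.
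\end{abstract}
\maketitle
{\small\noindent{\bf Keywords:} Liouville theorems, Lipschitz epigraphs, Lane--Emden systems, Green function, second critical exponent, a priori estimates.

\noindent{\bf 2020 MSC} Primary: 35B53; Secondary: 35B45, 35J47, 35J91, 35R11.}

\tableofcontents

\section{Introduction}

\subsection{Liouville theorems and blowing-up on non-smooth domains}

The blowing-up method of Gidas and Spruck \cite{GS,GS1} derives a priori estimates on a bounded domain from Liouville theorems on the limits of its rescalings. For a $C^1$ domain these limits are $\R^n$ and half-spaces. For a Lipschitz domain they are $\R^n$ and rotated copies of the following sets.

\begin{defn}
A \emph{Lipschitz epigraph} is a set $D=\{(x',x_n)\in\R^n\mid x_n>\varphi(x')\}$, where $\varphi$ is globally Lipschitz. We normalize $\varphi(0)=0$ and write $d(x)=\operatorname{dist}(x,\R^n\setminus D)$, so that $d(x)\le|x|$.
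\end{defn}

The model problem is
\begin{equation}\label{LE}
-\Delta u=u^p\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad 0\le u\in C^2(D)\cap C(\overline D).
\end{equation}
In a half-space there is no positive solution if $1<p\le\frac{n+2}{n-2}$ \cite{GS1}. Bounded solutions were excluded there for $p<\frac{n+1}{n-3}$ by Dancer \cite{Dan} and for all $p>1$ by Chen, Lin and Zou \cite{CLZ}. Monotone solutions were excluded by Dupaigne, Sirakov and Souplet \cite{DSS}, and recently for systems by Li and Souplet \cite{LS}. In general epigraphs, the identity of Esteban and Lions \cite{EL} applies to solutions of finite energy, but a blowing-up limit need not have finite energy.

McKenna and Reichel \cite{MR} obtained a priori estimates on Lipschitz domains below an exponent that depends on the domain. Dai and Qin \cite{DQ} developed the method of scaling spheres on generalized star-shaped domains and their complements. They deduced a priori estimates in the full subcritical range when the limiting domains are cones or complements of star-shaped sets. For higher order equations they require limits of the form $\R^{n-k}\times(0,\infty)^k$. A Lipschitz epigraph such as $\{x_n>\sin x_1\}$ is not star-shaped, and neither is its complement. Our purpose is to treat all Lipschitz epigraphs, for equations and systems, and to find where the Liouville property ends.

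Let $s\in(0,1)\cup\mathbb Z^+$. Put $(m,\tau)=(1,s)$ if $s<1$ and $(m,\tau)=(s,1)$ otherwise. Unless stated otherwise we assume
\[
n\ge2,\qquad n>2\tau,\qquad p,q>0,\qquad pq>1 .
\]
We consider
\begin{equation}\label{SYS}
(-\Delta)^su=v^p,\qquad(-\Delta)^sv=u^q\qquad\text{in }D,
\end{equation}
with Dirichlet conditions if $s\le1$ and Navier conditions if $s\ge2$. Set $w_j=(-\Delta)^ju$ and $w_{m+j}=(-\Delta)^jv$ for $0\le j<m$, with indices taken modulo $2m$. Then \eqref{SYS} reads
\begin{equation}\label{CYC}
(-\Delta)^\tau w_i=f_i:=w_{i+1}^{p_i}\quad\text{in }D,
\end{equation}
where $p_{m-1}=p$, $p_{2m-1}=q$, and all other $p_i$ equal $1$. By a \emph{nonnegative solution} we mean a classical solution of \eqref{CYC} such that every $w_i$ is nonnegative, continuous on $\R^n$ and zero outside $D$. If $\tau<1$, this includes $\int w_i(1+|x|)^{-n-2\tau}<\infty$. For $s\ge2$ the super poly-harmonic property is thus part of the definition, as in \cite{DQ}. It holds automatically for blowing-up limits. Single equations correspond to $p=q$ and $u=v$.

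The scaling exponents are
\[
\alpha=\frac{2s(p+1)}{pq-1},\qquad\beta=\frac{2s(q+1)}{pq-1},\qquad\sigma=\alpha+\beta+2s .
\]
With $\alpha_j=\alpha+2\tau j$ and $\alpha_{m+j}=\beta+2\tau j$, system \eqref{CYC} is invariant under $w_i\mapsto\lambda^{\alpha_i}w_i(\lambda\,\cdot)$. We measure the size of a solution by
\[
M=\sum_iw_i^{1/\alpha_i}.
\]
The inequality $\sigma>n$ says that $(p,q)$ lies below the critical hyperbola:
\begin{equation}\label{SUB}
\frac1{p+1}+\frac1{q+1}>\frac{n-2s}n .
\end{equation}

\subsection{Liouville theorems in Lipschitz epigraphs and their sharpness}

The first two theorems assume no boundedness, growth, monotonicity or stability.

\begin{thm}\label{T-sys}
Assume \eqref{SUB}. In every Lipschitz epigraph, the only nonnegative solution of \eqref{SYS} is $u\equiv v\equiv0$.
\end{thm}

\begin{thm}\label{T-eq}
Let $D\subset\R^n$ be a Lipschitz epigraph and $p>1$. Then $u\equiv0$ is the only solution of \eqref{LE} in each of the following cases:
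\begin{itemize}
\item[(i)] $n\in\{2,3\}$ and $p$ is arbitrary;
\item[(ii)] $n\ge4$ and $p\le\frac{n+2}{n-2}$.
\end{itemize}
\end{thm}

In higher dimensions the Liouville theorem fails for large $p$, even for bounded solutions. By \cite{CLZ}, this cannot happen in a half-space.

\begin{thm}\label{T-ex}
Let $n\ge4$ and $p>\frac{n+1}{n-3}$. For all large $L$, problem \eqref{LE} has a positive solution in the cone $D_L=\{x_n>-L|x'|\}$, and this solution satisfies $u\le C(1+|x|)^{-\frac2{p-1}}$.
\end{thm}

\begin{cor}
Problem \eqref{LE} has only the trivial solution for every $p>1$ and every Lipschitz epigraph in $\R^n$ if and only if $n\le3$.
\end{cor}

\begin{rem}
The cone $D_L$ is star-shaped. Hence the decay assumption $u=o(|x|^{2-n})$ in the supercritical Liouville theorem of \cite{DQ} cannot be replaced by $u=O(|x|^{-2/(p-1)})$.
\end{rem}

\subsection{Tame solutions and the second critical exponent}

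Theorems \ref{T-sys} and \ref{T-eq} follow from a single result. It allows concentration at arbitrarily small scales, provided that the concentration set is sparse.

\begin{defn}\label{tame}
Let $0<\delta\le10^{-3}$. A point $z\in D$ is a \emph{$\delta$-peak} if $M(z)>\frac4{\delta d(z)}$. A set of $\delta$-peaks is \emph{separated} if the balls $B_{\delta d(z)}(z)$ are pairwise disjoint. A solution is \emph{tame} if, for some $\delta$, every separated set of $\delta$-peaks has at most $\frac1{1000\,\delta}$ points in each ball $B_{d(x)/4}(x)$, $x\in D$.
\end{defn}

A solution with $M\le C/d$ is tame, since it has no $\delta$-peaks for small $\delta$.

\begin{thm}\label{T-tame}
If $\sigma\ge n-1$, then every tame nonnegative solution of \eqref{SYS} in a Lipschitz epigraph is trivial.
\end{thm}

For \eqref{LE}, the condition $\sigma\ge n-1$ reads $(n-3)p\le n+1$. Together with Theorem \ref{T-ex} this gives an exact threshold.

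\begin{cor}
Let $n\ge4$ and $p>1$. Some Lipschitz epigraph in $\R^n$ carries a positive solution of \eqref{LE} with $u\le Cd^{-\frac2{p-1}}$ if and only if $p>\frac{n+1}{n-3}$.
\end{cor}

\begin{rem}
Two cases are not settled here. For $n\ge4$ and $\frac{n+2}{n-2}<p\le\frac{n+1}{n-3}$, we exclude only tame solutions of \eqref{LE}. On the critical hyperbola, we verify tameness only for the second order equation.
\end{rem}

The proof of Theorem \ref{T-tame} uses the inclusion $D+te_n\subset D$ for $t>0$, as does the identity in \cite{EL}. We express it through the Green function $G$. The derivative $(\partial_{x_n}+\partial_{y_n})G$ is nonnegative, and away from the diagonal it dominates $G/d$. This replaces the boundary integral in the Rellich identity by an interior one, in the same way for all orders. The cut-off errors can be absorbed everywhere except near the peaks. We therefore build the cut-off from a degenerate distance, in which it costs nothing to cross a neighbourhood of a peak.

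\subsection{Blowing-up analysis on Lipschitz domains: a priori estimates and existence}

Let $\Omega$ be a bounded Lipschitz domain, so that near each boundary point it lies above a Lipschitz graph in suitable coordinates. Consider the Dirichlet or Navier problem
\begin{equation}\label{BVP}
(-\Delta)^su=f(x,u,v)+t,\qquad(-\Delta)^sv=g(x,u,v)+t\qquad\text{in }\Omega,
\end{equation}
where $t\ge0$. Let $G_\Omega$ be the Green operator of $(-\Delta)^\tau$. A solution is a nonnegative pair in $C(\overline\Omega)^2$ with $u=G_\Omega^m(f+t)$ and $v=G_\Omega^m(g+t)$. Classical solutions are included. Write $[u,v]=u^{1/\alpha}+v^{1/\beta}$. We assume:
\begin{itemize}
\item[$(\mathbf F)$] $f,g\ge0$ are continuous on $\overline\Omega\times[0,\infty)^2$. There are positive $a,b\in C(\overline\Omega)$ such that, uniformly in $x$ as $[u,v]\to\infty$,
\[
f=a(x)v^p+o([u,v]^{\alpha+2s}),\qquad g=b(x)u^q+o([u,v]^{\beta+2s}).
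\]
\end{itemize}

\begin{thm}\label{T-bd}
Assume \eqref{SUB} and $(\mathbf F)$, and let $\Omega$ be any bounded Lipschitz domain. There is a constant $C$ such that $\|u\|_\infty+\|v\|_\infty+t\le C$ for all solutions of \eqref{BVP}.
\end{thm}

\begin{thm}\label{T-exist}
Assume in addition that $f=o([u,v]^\alpha)$ and $g=o([u,v]^\beta)$, uniformly in $x$ as $[u,v]\to0$. Then \eqref{BVP} with $t=0$ has a nontrivial solution. Both components are positive if $f>0$ for $v>0$ and $g>0$ for $u>0$.
\end{thm}

\begin{rem}\label{scalar}
Both theorems apply to the equation $(-\Delta)^su=F(x,u)$ with $F\sim a(x)u^p$ at infinity, $p>1$ and $(n-2s)p<n+2s$. Take $f=F(x,v)$ and $g=F(x,u)$, and work on the diagonal $u=v$.
\end{rem}

Section 2 contains the estimates for the Green function and local estimates for solutions. Section 3 proves Theorem \ref{T-tame}, and Section 4 deduces Theorems \ref{T-sys} and \ref{T-eq}. Section 5 constructs the supercritical solutions. Section 6 treats bounded domains. Constants $c,C$ may depend on $n,s,p,q$ and, except in Section 5, on the Lipschitz constant of $\varphi$.

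\section{The Green function above a Lipschitz graph and local estimates}

\subsection{A pointwise Rellich inequality}

We call $h$ $\tau$-harmonic where $(-\Delta)^\tau h=0$. If $\tau<1$, the condition $h\ge0$ refers to all of $\R^n$. We use two known facts.
\begin{itemize}
\item[$(\mathbf P_1)$] If $h\ge0$ is $\tau$-harmonic in $B_r(x)$, then $|\nabla h(x)|\le Ch(x)/r$.
\item[$(\mathbf P_2)$] There is $\kappa\in(0,\frac12)$, depending only on $n$, $\tau$ and the Lipschitz constant, with the following property. Let $\xi\in\partial D$. Let $h\ge0$ be $\tau$-harmonic in $D\cap B_r(\xi)$, continuous in $B_r(\xi)$ and zero outside $D$. Then $\partial_nh\ge\kappa h/d$ in $D\cap B_{\kappa r}(\xi)$.
\end{itemize}
For $\tau=1$, $(\mathbf P_1)$ is elementary and $(\mathbf P_2)$ is due to Caffarelli; see \cite{Caf} and \cite[Chapter 11]{CS}. For $\tau<1$ both are due to Bogdan, Kulczycki and Nowak \cite[Sections 3 and 4]{BKN}.

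Let $\Gamma(x)=c_{n,\tau}|x|^{2\tau-n}$ be the fundamental solution, and let $G$ be the Green function of $(-\Delta)^\tau$ in $D$, extended by zero. It is symmetric, and $G(x,\cdot)$ is continuous on $\R^n\setminus\{x\}$. The difference $\Gamma(x-y)-G(x,y)$ is nonnegative, smooth in $D\times D$ and $\tau$-harmonic in each variable. Comparison with a ball gives $G(x,y)\ge c\Gamma(x-y)$ for $|x-y|\le d(x)/2$. By $(\mathbf P_1)$,
\begin{equation}\label{grad}
|\nabla_yG(x,y)|\le\frac{C\,G(x,y)}{\min\{d(y),|x-y|\}} .
\end{equation}

\begin{prop}\label{kernel}
Let $0<\delta<1$. For all distinct $x,y\in D$ and all $a,b\ge0$,
\[
a\,\partial_{x_n}G+b\,\partial_{y_n}G\ \ge\ c_\delta\Big(\frac a{d(x)}+\frac b{d(y)}\Big)G\,\mathbf 1_{\{|x-y|\ge\delta\min(d(x),d(y))\}}-C\frac{|a-b|}{|x-y|}\,G .
\]
\end{prop}

\begin{proof}
\emph{Step 1. One derivative.} We claim that
\begin{equation}\label{one}
\partial_{y_n}G\ge\Big(\frac\kappa{d(y)}-\frac C{|x-y|}\Big)G .
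\end{equation}
If $d(y)\ge\kappa|x-y|/2$, this follows from \eqref{grad}. Otherwise let $\xi$ be a boundary point nearest to $y$, and let $r=|x-y|/2$. Then $x\notin B_r(\xi)$ and $y\in B_{\kappa r}(\xi)$, so $(\mathbf P_2)$ applies to $G(x,\cdot)$.

\emph{Step 2. Simultaneous translation.} Put $\mathcal T=(\partial_{x_n}+\partial_{y_n})G$, and for $t>0$ put
\[
\Psi_t(x,y)=G(x+te_n,y+te_n)-G(x,y).
\]
The first term is the Green function of $D-te_n\supset D$. Hence $\Psi_t(x,\cdot)\ge0$ on $\R^n$, and $\mathcal T\ge0$. The poles cancel, so $\Psi_t(x,\cdot)$ is $\tau$-harmonic in all of $D$.

Suppose that $\ell:=d(y)\le d(x)$ and $|x-y|\ge\delta\ell$. Let $\xi$ be a boundary point nearest to $y$, and let $y_1=\xi+\varepsilon(y-\xi)$ with $0<\varepsilon<\kappa$. Every $z\in[y,y_1]$ satisfies $d(z)=\ell-|y-z|\ge\varepsilon\ell$ and
\[
|x-z|\ge\max\{\delta\ell-|y-z|,\ d(x)-d(z)\}\ge\delta\ell/2 .
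\]
Integrating $(\mathbf P_1)$ and \eqref{grad} along this segment gives
\[
\Psi_t(x,y)\ge c_\varepsilon\Psi_t(x,y_1),\qquad G(x,y_1)\ge c_{\varepsilon,\delta}\,G(x,y).
\]
Next, $x\notin B_\ell(\xi)$ and $|x-y_1|\ge\ell/2$. Use $(\mathbf P_2)$ with $r=\ell$ in the second variable, and \eqref{grad} in the first. For a fixed small $\varepsilon$ we get
\[
\mathcal T(x,y_1)\ge\Big(\frac\kappa{\varepsilon\ell}-\frac C\ell\Big)G(x,y_1)\ge\frac{G(x,y_1)}\ell .
\]
Since $\mathcal T=\lim_{t\to0}\Psi_t/t$ and $\mathcal T$ is symmetric, it follows that
\begin{equation}\label{two}
\mathcal T\ge c_\delta\Big(\frac1{d(x)}+\frac1{d(y)}\Big)G\qquad\text{if }|x-y|\ge\delta\min\{d(x),d(y)\}.
\end{equation}

\emph{Step 3.} By symmetry assume $b\ge a$. The left side of the desired inequality equals $a\mathcal T+(b-a)\partial_{y_n}G$. Apply \eqref{one}, \eqref{two} and $\mathcal T\ge0$.
\end{proof}

\subsection{Integral representation and Harnack inequality}

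Call a ball $B=B_r(x_0)$ \emph{admissible} if $r\le d(x_0)/8$. For such a ball,
\begin{equation}\label{comp}
G(x,y)\le C(r/\varrho)^nG(z,y)\qquad\text{if }x,z\in B,\quad0<\varrho\le r,\quad|x-y|\ge\varrho .
\end{equation}
For $y\notin B_{2r}(x_0)$ this follows by integrating \eqref{grad} from $x$ to $z$. For $y\in B_{2r}(x_0)$ it follows from $G(z,y)\ge cr^{2\tau-n}$ and $G\le\Gamma$.

In the rest of this section $(w_i)$ is a nontrivial nonnegative solution.

\begin{lem}\label{rep}
Each $w_i$ is positive and smooth in $D$, and $w_i=Gf_i:=\int G(\cdot,y)f_i(y)\dd y$. If $B$ is admissible with radius $r$ and $a_i=\inf_Bw_i$, then
\begin{equation}\label{mass}
c\,r^{2\tau}a_{i+1}^{p_i}\le r^{2\tau-n}\int_Bf_i\le Ca_i,\qquad a_i\le Cr^{-\alpha_i}.
\end{equation}
\end{lem}

\begin{proof}
The maximum principle on an exhaustion of $D$ gives $w_i=Gf_i+h_i$, where $h_i\ge0$ is $\tau$-harmonic in $D$. Going around the cycle shows that all $w_i$ are positive. They are then smooth by interior regularity.

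Since $G\ge cr^{2\tau-n}$ on $B\times B$, the first part of \eqref{mass} holds. Thus the numbers $A_i=r^{\alpha_i}a_i$ satisfy $A_{i+1}^{p_i}\le CA_i$. Going around the cycle gives $A_i^{pq}\le CA_i$, so $A_i\le C$.

By $(\mathbf P_1)$ and $h_i\le w_i$ we now have $h_i\le Cd^{-\alpha_i}$. Hence $h_i(x+te_n)\to0$ as $t\to\infty$. Also $h_i$ vanishes continuously on $\partial D$, so $(\mathbf P_2)$ with $r\to\infty$ gives $\partial_nh_i\ge0$. Therefore $h_i\equiv0$.
\end{proof}

We shall use the following standard iteration lemma \cite[Chapter V]{Gia}. If $S\ge0$ is bounded on $[t_0,t_1]$ and $S(t)\le\frac12S(t')+A(t'-t)^{-N}$ whenever $t<t'$, then $S(t_0)\le C_NA(t_1-t_0)^{-N}$.

\begin{lem}\label{harnack}
If $B_r(x_0)$ is admissible and $M\le32/r$ on it, then
\[
\sup_{B_{r/2}(x_0)}w_i\le C\inf_{B_r(x_0)}w_i\qquad\text{for all }i .
\]
\end{lem}

\begin{proof}
Rescale so that $r=1$, and put $S_i(t)=\sup_{B_t(x_0)}w_i$. Split $Gf_i(x)$ at $|x-y|=\varrho$ and use \eqref{comp}. For $t+\varrho\le1$ this gives
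\[
S_i(t)\le C\varrho^{-n}a_i+C\varrho^{2\tau}S_{i+1}(t+\varrho)^{p_i}.
\]
Apply this $2m$ times, using $a_{i+1}^{p_i}\le Ca_i$. For some $N$ we obtain
\[
S_i(t)\le C\varrho^{-N}a_i+C\varrho^{2\tau}S_i(t+2m\varrho)^{pq}\qquad\text{if }t+2m\varrho\le1 .
\]
Since $S_i\le32^{\alpha_i}$ and $pq>1$, the last term is at most $\frac12S_i(t+2m\varrho)$ for all $\varrho$ below a fixed constant. The iteration lemma finishes the proof.
\end{proof}

\begin{lem}\label{pick}
If $z$ is a $\delta$-peak and $r=\delta d(z)$, then there is a ball $B_\lambda(y)\subset B_{r/2}(z)$ on which $M\ge c/\lambda$. The constant $c$ is independent of $\delta$.
\end{lem}

\begin{proof}
Let $y$ maximize $(r/2-|y-z|)M(y)$ on $\overline{B_{r/2}(z)}$, and put $\lambda=1/M(y)$. The maximum exceeds $2$. Hence $B_\lambda(y)\subset B_{r/2}(z)$ and $M\le2/\lambda$ on $B_\lambda(y)$. Lemma \ref{harnack} gives $w_i\ge cw_i(y)$ on this ball.
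\end{proof}

\section{Cut-off functions adapted to the peaks and proof of Theorem \ref{T-tame}}

Suppose that a nontrivial tame solution exists. Fix $\delta$ as in Definition \ref{tame}; in this section constants may depend on it. Put $k_0=\lfloor\frac1{1000\delta}\rfloor\ge1$. Let $Z$ be a maximal separated set of $\delta$-peaks, and let $B^z=B_{10\delta d(z)}(z)$ for $z\in Z$.

\medskip
\emph{Step 1. A degenerate distance.} A chain from $0$ to $x$ consists of points $z_1,\dots,z_k\in Z$, where $k\ge0$, and points $x_j^-,x_j^+\in B^{z_j}$. Put $x_0^+=0$ and $x_{k+1}^-=x$. The gaps of the chain are $\ell_j=|x_j^+-x_{j+1}^-|$ for $0\le j\le k$, and we set $\ell_j=0$ for $j>k$. Let $\rho(x)$ be the infimum of $\ell=\sum\ell_j$ over all chains. Then $\rho$ is $1$-Lipschitz and constant on each $B^z$. We claim that
\begin{equation}\label{rho}
|x|/2\le\rho(x)\le|x| .
\end{equation}

The upper bound comes from $k=0$. For the lower bound we may remove loops, so that the $z_j$ are distinct. Write $d_j=d(z_j)$. Call $j$ \emph{exceptional} if $\ell_j+\dots+\ell_{j+k_0-1}<d_j/8$. For such $j$ we have $|z_{j+i}-z_j|<d_j/4$ for all $i\le\min\{k_0,k-j\}$. This follows by induction on $i$, because the earlier balls have diameter at most $25\delta d_j$, and so
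\[
|z_{j+i}-z_j|\le\tfrac18d_j+25\delta k_0d_j+10\delta\big(d_j+|z_{j+i}-z_j|\big).
\]
By tameness, $B_{d_j/4}(z_j)$ does not contain $k_0+1$ points of $Z$. Thus $j>k-k_0$, and the same estimate gives $|x-z_j|\le d_j/2$. Hence there are at most $k_0$ exceptional indices, and each has $d_j\le2d(x)\le2|x|$. The sum of $d_j$ over the other indices is at most $8k_0\ell$. Therefore
\[
|x|\le\ell+20\delta\sum_jd_j\le\ell+20\delta k_0(8\ell+2|x|)\le1.16\,\ell+0.04\,|x| ,
\]
which proves \eqref{rho}.

\medskip
\emph{Step 2. The energy density and its far part.} Put $i^*=2m-1-i$. Then $\alpha_i+\alpha_{i^*}+2\tau=\sigma$, and
\[
\sum_if_{i^*}\nabla w_i=\nabla H,\qquad H:=\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}+\sum_{j=1}^{m-1}w_jw_{2m-j}.
\]
The function $\nu(x,y)=\sum_if_{i^*}(x)f_i(y)$ is symmetric. Define
\[
e(x)=\int G\nu\dd y=\sum_if_{i^*}(x)w_i(x),\qquad e^*(x)=\int_{|y-x|\ge\delta d(x)}G\nu\dd y .
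\]
Then $0\le H\le e$ and $0<e^*\le e$ in $D$. By \eqref{comp} and \eqref{mass}, each ball $B=B_{d(x_0)/8}(x_0)$ satisfies
\[
\int_Be^*\le C\sum_ia_i\int_Bf_{i^*}\le Cd(x_0)^{n-\sigma}.
\]
A Whitney covering therefore gives
\begin{equation}\label{growth}
\int_{D\cap B_{2R}}d^\sigma e^*\le CR^n\qquad\text{for all }R>0 .
\end{equation}

We also claim that every $x\in D$ satisfies the alternative
\begin{equation}\label{alt}
\rho\text{ is constant on }B_{\delta d(x)}(x)\qquad\text{or}\qquad e(x)\le Ce^*(x).
\end{equation}
By maximality, each $\delta$-peak lies within $3\delta d(z)$ of some $z\in Z$. If $B_{4\delta d(x)}(x)$ contains a $\delta$-peak, then $|x-z|\le8\delta d(z)$ for this $z$. Hence $B_{\delta d(x)}(x)\subset B^z$, and the first option holds.

Otherwise Lemma \ref{harnack} applies with $r=4\delta d(x)$. Thus $f_i$ is comparable to $f_i(x)$ on $B_{2\delta d(x)}(x)$. The part of $Gf_i(x)$ from $|y-x|<\delta d(x)$ is then at most $C$ times the part from $\delta d(x)\le|y-x|<2\delta d(x)$. This is the second option.

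\medskip
\emph{Step 3. The localized translation inequality.} Let $\zeta\ge0$ be Lipschitz with compact support in $D$. Since $f_i$ and $\Gamma-G$ are smooth and \eqref{grad} holds, we have
\[
\partial_nw_i(x)=\lim_{\varepsilon\to0}\int_{|x-y|>\varepsilon}\partial_{x_n}G(x,y)f_i(y)\dd y
\]
locally uniformly in $D$. Multiply by $\zeta f_{i^*}$, sum over $i$, integrate, and symmetrize in $x$ and $y$. The result is
\[
-2\int H\,\partial_n\zeta=\lim_{\varepsilon\to0}\iint_{|x-y|>\varepsilon}\big(\zeta(x)\partial_{x_n}G+\zeta(y)\partial_{y_n}G\big)\nu .
\]
Proposition \ref{kernel} and the symmetry of $G\nu$ now give
\begin{equation}\label{main}
\int_D\frac{\zeta e^*}d\le C\iint\frac{(\zeta(x)-\zeta(y))_+}{|x-y|}\,G\nu+C\int_D|\nabla\zeta|\,e .
\end{equation}

Put $\chi=(1-\rho/R)_+$ and $\eta=\chi^{\sigma+1}$. By \eqref{rho}, $\eta$ vanishes outside $B_{2R}$. We show that \eqref{main} also holds for $\eta$. Apply it to $\zeta=\min\{\eta,(d/\varepsilon-1)_+\}$. This function is $C/\varepsilon$-Lipschitz for small $\varepsilon$. In $D$ it differs from $\eta$ only on $\Sigma_\varepsilon=D\cap B_{2R}\cap\{d<2\varepsilon\}$. Points of $\Sigma_\varepsilon$, and pairs with a point in $\Sigma_\varepsilon$, contribute at most
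\[
\frac C\varepsilon\int_{\Sigma_\varepsilon}e\le CR^{n-1}\sup_{\Sigma_\varepsilon}e
\]
to the right side. This tends to $0$ with $\varepsilon$, because $e$ vanishes continuously on $\partial D$. Monotone convergence handles the left side.

\medskip
\emph{Step 4. Conclusion.} We have $(\eta(x)-\eta(y))_+\le(\sigma+1)\chi(x)^\sigma|x-y|/R$. Suppose that $x$ satisfies the first option in \eqref{alt}. Then $\nabla\eta(x)=0$, and only points $y$ with $|y-x|\ge\delta d(x)$ contribute to \eqref{main}. At every other $x$ we have $e(x)\le Ce^*(x)$. Hence
\[
\int_D\chi^{\sigma+1}\frac{e^*}d\le C\int_D\chi^\sigma\,\frac dR\,\frac{e^*}d<\infty .
\]
By Young's inequality, $C\chi^\sigma d/R\le\frac12\chi^{\sigma+1}+C'(d/R)^{\sigma+1}$. Absorbing the first term and using \eqref{growth}, we obtain
\begin{equation}\label{final}
\int_{D\cap B_{R/2}}\frac{e^*}d\le C\int_{D\cap B_{2R}}\Big(\frac dR\Big)^{\sigma+1}\frac{e^*}d\le CR^{\,n-1-\sigma}.
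\end{equation}
Since $\sigma\ge n-1$, it follows that $e^*/d\in L^1(D)$. We have $d/R\le2$ on $B_{2R}$, so the middle term of \eqref{final} tends to $0$ as $R\to\infty$ by dominated convergence. Thus $e^*=0$ almost everywhere, a contradiction. \qed

\section{Tameness and proofs of Theorems \ref{T-sys} and \ref{T-eq}}

\subsection{The whole space}

The next proposition is not new. For $s=1$ it is the Lane--Emden conjecture, proved in \cite{OAI}; see also \cite{Mit}. Fractional and poly-harmonic versions are in \cite{MW,Le}. We need it only for bounded solutions, but for all our $s,p,q$, so we include a short proof. The comparison of intervals is the idea of \cite{OAI}, and averaging is used to discard long intervals in \cite{Mit}.

\begin{prop}\label{whole}
Assume \eqref{SUB}. Let $w_i\ge0$ be bounded and continuous on $\R^n$. Suppose that $w_i=\Gamma*w_{i+1}^{p_i}+c_i$ with constants $c_i\ge0$. Then all $w_i$ vanish.
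\end{prop}

\begin{proof}
Each $c_i$ is zero, since otherwise $w_{i-1}$ would be infinite. Suppose that the solution is nontrivial, hence positive. If $n\le2s$, the $m$-fold potential of $v^p$ is infinite. So $n>2s$ and
\[
u=K*g,\qquad v=K*f,\qquad\text{where }f=u^q,\quad g=v^p,\quad K=c|x|^{2s-n}.
\]
The proofs of \eqref{comp} and \eqref{mass}, applied to $K$, give for all $x$
\begin{equation}\label{wmass}
\int_{B_1(x)}(u+v+f+g)\le C,\qquad\int_{|x-y|\ge\delta}K(x-y)(f+g)(y)\dd y\le C_\delta .
\end{equation}
These constants do not depend on the solution. Let $\eta=e^{-|x|}$ and $E=\int\eta(fu+gv)<\infty$. We show that $E\le C$. Applied to all dilations of the solution, this gives $\int_{B_R}u^{q+1}\le CR^{n-\sigma}\to0$, which is absurd.

Call a quantity negligible if its size is at most $C\delta E+C_\delta$. The difference $\int\eta fu-\int\eta gv$ is negligible, as one sees by splitting the double integral at $|x-y|=\delta$.

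Fix a unit vector $\omega$. Let $I,J$ be bounded intervals on distinct lines parallel to $\omega$. Let $k(I,J)$ be the mean of $\int_JK(x-y)\dd y$ over the two endpoints $x$ of $I$. With $\theta=\frac{x-y}{|x-y|}$, we have
\begin{equation}\label{int}
\int_I\int_J\big(2-(n-2s)(\theta\cdot\omega)^2\big)K\le|I|\,k(I,J)+|J|\,k(J,I).
\end{equation}
Indeed, the left side is the derivative of $\int_I\int_JK$ under dilation in the direction $\omega$. Dilating each interval about its own midpoint produces the right side. The remaining motion separates the midpoints. It does not increase $\int_I\int_JK$, because convolutions of symmetric decreasing functions on $\R$ are symmetric decreasing.

On each line parallel to $\omega$, write $f=\int_0^\infty\sum_I\mathbf 1_I\dd t$, where $I$ runs over the components of $\{f>t\}$. Let $f_\omega$ be the part coming from components of length at most $\delta$, and define $g_\omega$ likewise. At the endpoints of such a component, $t^{1/q}=u\ge K*g_\omega$. Also $\int_0^ft^{1/q}\dd t=\frac q{q+1}fu$.

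Multiply \eqref{int} by $\inf_{I\cup J}\eta$. Sum over the short components $I$ of $f$ and $J$ of $g$ with $\operatorname{dist}(I,J)\le\delta$, and integrate over lines and levels. Replacing the weight by $\eta(x)$ and restoring the distant pairs causes negligible errors. Up to these errors,
\[
\iint\eta(x)\big(2-(n-2s)(\theta\cdot\omega)^2\big)Kf_\omega(x)g_\omega(y)\le\frac q{q+1}\int\eta fu+\frac p{p+1}\int\eta gv .
\]

Suppose that $x$ lies in a long component at a level $t>\Lambda^q$. Then $u>\Lambda$ on a segment of length $\delta/2$ from $x$ in one of the directions $\pm\omega$. By \eqref{wmass}, this happens for a fraction at most $C_\delta/\Lambda$ of all $\omega$. Choosing $\Lambda=\Lambda(\delta)$ large, we see that the mean of $f-f_\omega$ over $\omega$ is at most $\delta f+C_\delta$. The same holds for $g$. After averaging over $\omega$ we may therefore replace $f_\omega,g_\omega$ by $f,g$ with negligible error. The mean of $(\theta\cdot\omega)^2$ is $1/n$, so
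\[
\Big(\frac1{p+1}+\frac1{q+1}-\frac{n-2s}n\Big)E\le C\delta E+C_\delta .
\]
For small $\delta$, \eqref{SUB} gives $E\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{T-sys}}

By Theorem \ref{T-tame} it suffices to show that $Md$ is bounded. We use the doubling argument of \cite{PQS}. Suppose that $M(z_k)d(z_k)\to\infty$. Let $y_k$ maximize $(d(z_k)/2-|y-z_k|)M(y)$ on $\overline{B_{d(z_k)/2}(z_k)}$. Rescale about $y_k$ by the length $1/M(y_k)$. We obtain solutions $w^k$ in domains containing balls $B_{R_k}$, where $R_k\to\infty$, with $M_k(0)=1$ and $M_k\le2$ on $B_{R_k}$. Their Green functions satisfy $\Gamma-G_k\to0$ locally uniformly.

Fix $\varrho>1$. By Lemma \ref{rep}, $w_i^k-G_k(f_i^k\mathbf 1_{B_\varrho})$ is nonnegative, and it is bounded and $\tau$-harmonic in $B_\varrho$. By $(\mathbf P_1)$ it is $C/\varrho$-Lipschitz on $B_{\varrho/2}$. The potentials $\Gamma*(f_i^k\mathbf 1_{B_\varrho})$ are equicontinuous. Hence a subsequence of $w^k$ converges locally uniformly to a bounded limit $w$ with $M(0)=1$.

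The function $w_i-\Gamma*(w_{i+1}^{p_i}\mathbf 1_{B_\varrho})$ is nonnegative and $C/\varrho$-Lipschitz on $B_{\varrho/2}$. Letting $\varrho\to\infty$, we contradict Proposition \ref{whole}. \qed

\subsection{Proof of Theorem \ref{T-eq}}

The case $n=2$ follows from the case $n=3$ by adding a variable. Subcritical exponents are covered by Theorem \ref{T-sys}. In the two remaining cases $\sigma>n-1$, so it suffices to prove that every positive solution is tame. Here $\alpha=\frac2{p-1}$ and $M=2u^{1/\alpha}$.

\medskip
\emph{Case (i). $n\ge3$ and $p=\frac{n+2}{n-2}$.} We use Schoen's energy estimate, proved in \cite{LZ}: every positive solution in $B_{3R}$ satisfies $\int_{B_R}u^{2n/(n-2)}\le C(n)$. By covering, $\int_{B_{d(x)/2}(x)}M^n\le C$ for all $x\in D$. By Lemma \ref{pick}, every $\delta$-peak $z$ has $\int_{B_{\delta d(z)}(z)}M^n\ge c$. So the number of separated $\delta$-peaks in $B_{d(x)/4}(x)$ is bounded independently of $x$ and $\delta$. Hence $u$ is tame.

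\medskip
\emph{Case (ii). $n=3$ and $p>5$.} For an admissible ball put
\[
A(x,r)=r^{\alpha-3}\int_{B_r(x)}u .
\]

\emph{Step 1. An energy bound.} Rescale the ball to $B_1$ and write $A=A(0,1)$. Superharmonicity and \eqref{mass} give
\[
A\le C\inf_{B_1}u\le C,\qquad\int_{B_1}u^p\le CA .
\]
Let $F(t)=\int_{B_t}u^{p+1}$. We estimate $F$ on a well chosen sphere, following \cite{SZ,Sou}. Since $p\ne5$, the Pohozaev identity gives
\begin{equation}\label{poh}
F(\varrho)\le C\int_{\partial B_\varrho}\big(u^{p+1}+|\nabla u|^2+u^2\big),\qquad\tfrac12\le\varrho\le1 .
\end{equation}
Put $b=\frac{1-p\varepsilon}{1+\varepsilon}$. Fix $\varepsilon>0$ so small that $p(p+1)\varepsilon\le\frac12$ and $\mu:=\frac{2bp}{p+1}>1$.

Let $\frac12\le t<t'\le1$. H\"older's inequality gives $\int_{B_{t'}}u^{p(1+\varepsilon)}\le CA^{1-p\varepsilon}F(t')^{p\varepsilon}$. By the interior Calder\'on--Zygmund estimate and Fubini's theorem, some $\varrho\in(t,t')$ satisfies
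\[
\big\|\,u+|\nabla u|+|D^2u|\,\big\|_{L^{1+\varepsilon}(\partial B_\varrho)}\le C(t'-t)^{-N}A^b\big(1+F(t')\big)^{p\varepsilon}.
\]
On a two-dimensional sphere, $W^{2,1+\varepsilon}\subset L^\infty$ and $W^{1,1+\varepsilon}\subset L^2$. Thus \eqref{poh} and $A\le C$ yield
\[
F(t)\le C(t'-t)^{-N'}A^{2b}\big(1+F(t')\big)^{1/2}.
\]
The iteration lemma gives $F(\frac34)\le C$. Using the inequality once more gives $F(\frac12)\le CA^{2b}$. By H\"older's inequality,
\begin{equation}\label{super}
\int_{B_{1/2}}u^p\le CA^\mu .
\end{equation}

\emph{Step 2. Smallness passes to smaller scales.} The function $u-\Gamma*(u^p\mathbf 1_{B_{1/2}})$ is harmonic in $B_{1/2}$ and at most $u$. So it is at most $CA$ on $B_{1/4}$. Together with \eqref{super}, this gives for $\theta\le\frac14$
\[
A(x,\theta r)\le C\theta^\alpha A(x,r)+C_\theta A(x,r)^\mu .
\]
Fix $\theta$ with $C\theta^\alpha\le\frac12$. Since $\mu>1$, there is $\varepsilon_0>0$ such that $A(x,r)\le\varepsilon_0$ implies $A(x,\theta r)\le A(x,r)$. By iteration, it then implies $A(x,\varrho)\le CA(x,r)$ for all $\varrho\le r$.

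\emph{Step 3. Counting the peaks.} Let $z$ be a $\delta$-peak and $r=\delta d(z)$. The ball from Lemma \ref{pick} has $A(y,\lambda)\ge c$. Step 2 gives $A(y,r/2)\ge c$, and hence $A(z,r)\ge c$. By Jensen's inequality,
\[
\int_{B_r(z)}u^p\ge c\,(\delta d(z))^{1-\alpha}.
\]
On the other hand, \eqref{mass} gives $\int_{B_{d(x)/2}(x)}u^p\le Cd(x)^{1-\alpha}$. So $B_{d(x)/4}(x)$ contains at most $C\delta^{\alpha-1}$ separated $\delta$-peaks, with $C$ independent of $\delta$. This is less than $\frac1{1000\delta}$ for small $\delta$. Hence $u$ is tame. \qed

\section{Supercritical solutions in Lipschitz cones and proof of Theorem \ref{T-ex}}

Here $s=1$ and $n\ge4$. The assumption on $p$ reads $\alpha=\frac2{p-1}<\frac{n-3}2$. Let $U$ be the radial solution of $-\Delta U=U^p$ in $\R^n$ with $U(0)=1$. It is positive and decreasing, and $r^2U^{p-1}\to A_0:=\alpha(n-2-\alpha)$ as $r\to\infty$ \cite{JL}. Put
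\[
V=pU^{p-1},\qquad\langle x\rangle=(1+|x|^2)^{1/2},\qquad W=\langle x\rangle^{-\alpha},\qquad\|h\|_a=\sup\langle x\rangle^a|h| .
\]
Note that $W^p=\langle x\rangle^{-\alpha-2}$ and $-\Delta W\ge cW^p$. Hence $\Gamma*W^p\le CW$.

The following lemma is essentially due to D\'avila, del Pino and Musso \cite{DDM}. We prove the form that we need.

\begin{lem}\label{lin}
There is a linear operator $T_0$ such that $(-\Delta-V)T_0h=h$ in $\R^n$ and $\|T_0h\|_\alpha\le C\|h\|_{\alpha+2}$.
\end{lem}

\begin{proof}
Let $\|h\|_{\alpha+2}\le1$, and split $h$ into spherical harmonics.

\emph{Degrees $0$ and $1$.} The angular eigenvalues are $\lambda_0=0$ and $\lambda_1=n-1$. Take the solution $\phi_j$ of the radial equation that is $O(r^2)$ at the origin. In the variable $t=\log r$, the function $\psi=r^\alpha\phi_j$ satisfies
\[
\psi''+(n-2-2\alpha)\psi'+(r^2V-A_0-\lambda_j)\psi=O(1).
\]
The coefficient of $\psi'$ is positive. The coefficient of $\psi$ tends to
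\[
2(n-2-\alpha)-\lambda_j\ge n-3-2\alpha>0 .
\]
The equation is therefore exponentially stable as $t\to\infty$, and $\psi$ is bounded for $t\ge0$.

\emph{Degrees at least $2$.} On radial functions consider $\mathcal A=-\Delta+2nr^{-2}-V$. The function $z=-U'>0$ satisfies $\mathcal Az=(n+1)r^{-2}z$ and $z\le CW$. Hence the quadratic form of $\mathcal A$ is positive, and $\mathcal A$ obeys the maximum principle. The angular eigenvalues are now at least $2n$. So the Dirichlet problem in $B_R$ has a unique solution $\phi_R$ with only these degrees.

We have $r^{\alpha+2}\mathcal AW\to2n-(p-1)A_0=4+2\alpha$ at infinity, and $\mathcal AW\to+\infty$ at the origin. Thus $\mathcal A(W+C_0z)\ge cW^p$ for large $C_0$. By Kato's inequality, $y(r)=\|\phi_R(r\,\cdot)\|_{L^2(S^{n-1})}$ satisfies $\mathcal Ay\le CW^p$. Hence $y\le CW$. Interior estimates on dyadic annuli give $|\phi_R|\le CW$ on $B_{R/2}$. Taking the limit $R\to\infty$ along a fixed ultrafilter preserves linearity.
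\end{proof}

The operator $Th=\Gamma*h+T_0(V\,\Gamma*h)$ is also a right inverse of $-\Delta-V$. It satisfies
\begin{equation}\label{Tb}
\|Th\|_\alpha\le C\,\big\|\Gamma*|h|\big\|_\alpha .
\end{equation}

\medskip
\emph{Step 1. The removed cone has a small effect.} The function
\[
\Phi(x)=\int_0^\infty t^{n-3-\alpha}|x+te_n|^{2-n}\dd t
\]
is superharmonic and homogeneous of degree $-\alpha$. It is finite off the ray $\{-te_n\mid t\ge0\}$. By Fatou's lemma, $\Phi(x)\to\infty$ as $x\to-e_n$. So there are numbers $\theta_L\to0$ such that $\theta_L\Phi\ge|x|^{-\alpha}\ge W$ outside $D_L$. Put
\[
\gamma=\min\{p-1,1\},\qquad k_L=\min\{1,\theta_L\Phi/W\}^\gamma .
\]

Let $w$ be continuous with $\|w\|_\alpha<\infty$. Let $Pw$ be the continuous function that equals $w$ outside $D_L$, is harmonic in $D_L$, and vanishes at infinity. Comparison with $W$ and with $\theta_L\Phi$ gives
\begin{equation}\label{Pb}
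|Pw|\le\|w\|_\alpha\,k_L^{1/\gamma}\,W .
\end{equation}

We claim that $\omega_L:=\|\Gamma*(k_LW^p)\|_\alpha\to0$. For $R\ge1$ we have $k_L(Rz)\le k_L(z)$. With $R=\langle x\rangle$, it follows that
\[
R^\alpha\,\Gamma*(k_LW^p)(x)\le\int\Gamma\Big(\frac xR-z\Big)\min\{R,|z|^{-1}\}^{\alpha+2}\,k_L(z)\dd z .
\]
Either $R\le2$ or $|x/R|\ge\frac12$, and $\alpha+2<n$. So the kernels multiplying $k_L$ are uniformly integrable. They are also $O(|z|^{-n-\alpha})$ for $|z|\ge2$. Since $k_L\le1$ and $k_L\to0$ almost everywhere, the claim follows.

\medskip
\emph{Step 2. A fixed point.} For continuous $\phi$ with $\|\phi\|_\alpha\le\varepsilon\le1$, set
\[
u_\phi=U+\phi-P(U+\phi),\qquad\mathcal N(\phi)=|u_\phi|^p-U^p-V\phi .
\]
The derivative of $t\mapsto|t|^p$ is locally $\gamma$-H\"older. Together with \eqref{Pb}, this gives
\[
|\mathcal N(0)|\le Ck_LW^p,\qquad|\mathcal N(\phi_1)-\mathcal N(\phi_2)|\le C(\varepsilon^\gamma+k_L)W^p\,\|\phi_1-\phi_2\|_\alpha .
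\]
By \eqref{Tb}, the map $T\mathcal N$ has Lipschitz constant at most $C(\varepsilon^\gamma+\omega_L)$, and $\|T\mathcal N(0)\|_\alpha\le C\omega_L$. Fix a small $\varepsilon<U(e_n)/2$, and then take $L$ large. Then $T\mathcal N$ is a contraction of the ball $\|\phi\|_\alpha\le\varepsilon$ into itself.

At its fixed point, $-\Delta(U+\phi)=|u_\phi|^p$ in $\R^n$. So $u=u_\phi$ solves $-\Delta u=|u|^p$ in $D_L$, vanishes on $\partial D_L$, and satisfies $|u|\le CW$. It is a classical solution by interior regularity, and $u\ge0$ by the maximum principle. Finally,
\[
u(e_n)\ge U(e_n)-\varepsilon-C\theta_L\Phi(e_n)>0
\]
for large $L$. Hence $u>0$ in $D_L$. \qed

\section{A priori estimates and existence of solutions on Lipschitz domains}

We use the H\"older estimate up to the boundary under a uniform exterior cone condition. If $w$ is bounded and continuous, vanishes outside the domain, and has $(-\Delta)^\tau w$ bounded inside, then $w$ is H\"older continuous on $\R^n$. Its norm is controlled by these two bounds and by the cone. See \cite[Section 8.10]{GT} for $\tau=1$ and \cite{LZLH} for $\tau<1$.

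\subsection{Proof of Theorem \ref{T-bd}}

For a solution of \eqref{BVP}, put $w_j=G_\Omega^{m-j}(f+t)$ and $w_{m+j}=G_\Omega^{m-j}(g+t)$ for $0\le j<m$. These functions are nonnegative. Define $M$ as before. Since $u,v\ge t\,G_\Omega^m1$, we have
\begin{equation}\label{tb}
t\le C\min\{\|u\|_\infty,\|v\|_\infty\}.
\end{equation}
It is therefore enough to bound $M$.

Suppose that a sequence of solutions has $\lambda_k^{-1}:=\max M_k=M_k(x_k)\to\infty$, with $x_k\to\bar x$. On $\Omega_k=\lambda_k^{-1}(\Omega-x_k)$ put
\[
\tilde w_i^k(x)=\lambda_k^{\alpha_i}w_i^k(x_k+\lambda_kx)\le1 .
\]
By \eqref{tb}, both $\lambda_k^{\alpha+2s}t_k$ and $\lambda_k^{\beta+2s}t_k$ tend to $0$. By $(\mathbf F)$, the two rescaled nonlinear terms are
\[
a(x_k+\lambda_kx)\,\tilde v_k^{\,p}+o(1)\qquad\text{and}\qquad b(x_k+\lambda_kx)\,\tilde u_k^{\,q}+o(1),
\]
uniformly on $\Omega_k$. The domains $\Omega_k$ satisfy a uniform exterior cone condition. So a subsequence of $\tilde w^k$ converges locally uniformly on $\R^n$ to a bounded nonnegative limit with $M(0)=1$. Since $pq\ne1$, we can remove the factors $a(\bar x)$ and $b(\bar x)$ by multiplying $u$ and $v$ by constants. Along a further subsequence one of two cases occurs.

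\emph{Case (i). $\operatorname{dist}(0,\partial\Omega_k)\to\infty$.} The limit solves \eqref{CYC} in $\R^n$. Then $w_i-\Gamma*f_i$ is a nonnegative entire $\tau$-harmonic function, so it is constant by $(\mathbf P_1)$. This contradicts Proposition \ref{whole}.

\emph{Case (ii). $\operatorname{dist}(0,\partial\Omega_k)$ is bounded.} Then $\bar x\in\partial\Omega$. In a chart at $\bar x$, the rescaled boundaries are graphs with a common Lipschitz constant. A subsequence converges locally uniformly to an entire Lipschitz graph. The limit $w$ solves \eqref{CYC} above this graph, classically by interior regularity, and vanishes elsewhere. This contradicts Theorem \ref{T-sys}. \qed

\subsection{Proof of Theorem \ref{T-exist}}

We use the fixed point index, as in \cite{FLN}. The map
\[
\mathcal K(u,v)=\big(G_\Omega^mf(\cdot,u,v),\ G_\Omega^mg(\cdot,u,v)\big)
\]
is compact on the cone of nonnegative pairs in $C(\overline\Omega)^2$. Put $\mu(u,v)=\max\{\|u\|_\infty^{1/\alpha},\|v\|_\infty^{1/\beta}\}$.

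The assumption at $0$ gives $\mu(\mathcal KX)=o(\mu(X))$ as $X\to0$. So for small $r$ we have $X\ne\theta\mathcal KX$ whenever $\mu(X)=r$ and $0\le\theta\le1$. Hence the index of $\mathcal K$ on $\{\mu<r\}$ is $1$.

Let $Y=(G_\Omega^m1,G_\Omega^m1)$. By Theorem \ref{T-bd}, for large $R$ we have $X\ne\mathcal KX+tY$ whenever $\mu(X)=R$ and $t\ge0$. Hence the index on $\{\mu<R\}$ is $0$. So $\mathcal K$ has a fixed point with $r<\mu<R$. The positivity statement follows from the positivity of $G_\Omega$.

In the situation of Remark \ref{scalar}, $\mathcal K$ preserves the diagonal subcone, which contains $Y$. The same argument applies there. \qed

\end{document}
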